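\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsfonts,array}
\usepackage[OT2,T1]{fontenc}

\numberwithin{equation}{section}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\ovl}{\overline}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rad}{rad}
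\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Prime cubic twists of Mordell curves]{Prime cubic twists of Mordell curves and sums of two rational cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ be any non-zero integer. We prove that the $3^\infty$-Selmer group of $y^2=x^3+dp^2$ has corank $0$ for a positive proportion of the primes $p$, and corank $1$ for more than one fifth of them. In particular, for every integer $N\neq0$, the number $Np$ is not a sum of two rational cubes for a positive proportion of primes $p$. Using a recent $3$-converse theorem, we deduce that $Np$ is a sum of two rational cubes for more than one fifth of the primes. We also deduce that a primitive binary cubic form, whose discriminant is neither a square nor $-3$ times a square, represents a positive proportion of the primes over $\Q$.
\end{abstract}

\maketitle

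\section{Introduction and main results}

The question of which numbers are sums of two rational cubes is one of the oldest in the arithmetic of elliptic curves. In the nineteenth century P\'epin and Sylvester showed by descent that an odd prime $p\equiv 2,5\bmod 9$ is not such a sum, and much of the later work concerns the numbers $Np$ and $Np^2$, where $N$ is a small fixed integer and $p$ is a varying prime. These are questions about cubic twists. For an integer $d\neq0$ and a positive rational number $n$, put
$$E_{d,n}: y^2=x^3+dn^2 .$$
Every elliptic curve over $\Q$ with $j$-invariant $0$ is some $E_{d,1}$, and the $E_{d,n}$ are its cubic twists. The curve $x^3+y^3=Nn$ is birational to $E_{d,n}$ with $d=-432N^2$.

For an elliptic curve $E/\Q$, the $3^\infty$-Selmer group lies in the exact sequence
$$0\to E(\Q)\otimes\Q_3/\Z_3\to \Sel_{3^\infty}(E)\to \Sha(E)[3^\infty]\to0,$$
where $\Sha(E)$ is the Tate--Shafarevich group. We write $r_3(E)$ for the $\Z_3$-corank of $\Sel_{3^\infty}(E)$. It is an isogeny invariant and an upper bound for the rank of $E(\Q)$. According to the conjecture of Birch and Swinnerton-Dyer, both numbers are equal to $\ord_{s=1}L(E,s)$.

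A conjecture of Silverman (see \cite{ono}) predicts that every elliptic curve over $\Q$ has infinitely many quadratic twists by $\pm p$, with $p$ prime, of rank zero, and infinitely many of positive rank. This paper is about its counterpart for cubic twists, which we formulate in a stronger form.

\begin{conj}\label{conj}
Let $d\neq0$, $e\in\{1,2\}$ and $r\in\{0,1\}$. Then for a positive proportion of the primes $p$ we have
$$\rank E_{d,p^e}(\Q)=\ord_{s=1}L(E_{d,p^e},s)=r.$$
\end{conj}

Here and below, the proportion of a set of primes means its lower natural density. Put
$$\beta=\prod_{j\geq0}\left(1-3^{-2j-1}\right)=0.6390\ldots.$$
In Section \ref{s4} we will show the following.

\begin{thm}\label{m1}
Let $d$ be any non-zero integer, and let $e\in\{1,2\}$.
\begin{enumerate}
\item The proportion of primes $p$ with $r_3(E_{d,p^e})=1$ is at least $\beta^2/2>1/5$.
\item The proportion of primes $p$ with $r_3(E_{d,p^e})=0$ is positive. It is at least $\beta^2/9>1/23$ if neither $d$ nor $-3d$ is a square.
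\end{enumerate}
\end{thm}

\begin{remark}
When $n$ runs over all integers, Alp\"oge, Bhargava and Shnidman \cite{abs} found the average size of the $2$-Selmer group of $E_{d,n}$, and Koymans and Smith \cite{ks} found the distribution of its $3$-Selmer group. These results give no information about the primes, which have density zero among the integers.
\end{remark}

To pass from Selmer groups to rational points and $L$-functions, we quote the following converse to the theorem of Gross--Zagier and Kolyvagin.

\begin{thm}[\cite{oai}]\label{converse}
Let $E/\Q$ be an elliptic curve with $r_3(E)=r\in\{0,1\}$. Then $\rank E(\Q)=\ord_{s=1}L(E,s)=r$, and $\Sha(E)$ is finite.
\end{thm}

We need it only for curves with complex multiplication. For these the case $r=0$ is a theorem of Burungale and Tian \cite{bt}, and there is earlier work on the case $r=1$ in \cite{kriz,fw}. The reference \cite{oai} is a recent preprint. It plays no part in Theorem \ref{m1} and is not needed for our statements about rank zero. All our assertions that rational points exist depend on it, though they would also follow from the finiteness of $\Sha(E_{d,p^e})[3^\infty]$.

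\begin{cor}\label{cubes}
Conjecture \ref{conj} holds. Moreover, for every integer $N\neq0$ and $e\in\{1,2\}$:
\begin{enumerate}
\item $Np^e$ is a sum of two rational cubes for more than $1/5$ of the primes $p$;
\item $Np^e$ is not a sum of two rational cubes for a positive proportion of the primes $p$.
\end{enumerate}
\end{cor}

\begin{remark}
Heegner points give a positive proportion of cube sums $Np$ for particular values of $N$. See Satg\'e \cite{satge} for $N=2$, Coward \cite{coward} for $N=25$, Dasgupta--Voight \cite{dv} for $N=1$ and Shu--Song--Yin \cite{ssy} for $N=3$. In \cite{oai}, Theorem \ref{converse} is applied to the case $N=1$ and $p\equiv4,7,8\bmod9$. For arbitrary $N$, the best previous result known to us is that of Jha, Majumdar and Sury \cite{jms}. They show that $Np$ is a cube sum for infinitely many primes $p$. Their primes are values of integral binary cubic forms, and form a set of density zero.
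\end{remark}

\begin{remark}
The classical descent by $3$-isogeny is not enough for general $N$. Suppose that $N$ is positive and cube-free, with $w$ prime factors congruent to $2$ modulo $3$. By \cite[Theorem 3.1]{kez}, the curve $E:x^3+y^3=Np^e$ satisfies
$$\rank E(\Q)+\dim_{\F_3}\Sha(E)[3]\geq w-2$$
for every $p\nmid N$. So if $w\geq4$, there is no such $p$ for which that descent bounds the rank by $1$. The inequality also shows that our twists of rank $0$ and $1$ have $\dim_{\F_3}\Sha(E)[3]\geq w-3$.
\end{remark}

We therefore use a second descent. In Section \ref{s2} we show that each of the two isogeny Selmer groups of $E_{d,p^e}$ has a subspace of codimension at most one which lies in a finite group independent of $p$. In Section \ref{s3} we show that the Cassels--Tate pairings on these two subspaces are determined by the Frobenius of $p$ in a fixed number field, and that they are jointly equidistributed among all alternating forms.

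Several ideas here come from earlier work. The comparison of Selmer groups at one prime follows Mazur and Rubin \cite{mr}. Governing fields for the Cassels--Tate pairing of quadratic twists were found by Smith \cite{smith} and Morgan \cite{morgan}. For cubic twists, Koymans and Smith \cite{ks} expressed the variation of the pairing through generalised R\'edei symbols, and our Proposition \ref{variation} is a formula of the same kind, adapted to a single varying prime.

In Section \ref{s5} we replace $x^3+y^3$ by other cubic forms.

\begin{thm}\label{m2}
Let $f\in\Z[x,y]$ be a binary cubic form of discriminant $\Delta\neq0$. If $f$ is irreducible over $\Q$, assume that neither $\Delta$ nor $-3\Delta$ is a square. Then the following are equivalent.
\begin{enumerate}
\item For every prime $v$, the set $f(\Q_v^2)$ contains a $v$-adic unit.
\item The equation $f(x,y)=p$ has a rational solution for a positive proportion of the primes $p$.
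\end{enumerate}
Both conditions hold if $f$ is primitive.
\end{thm}

Heath-Brown and Moroz \cite{hm} proved that an irreducible binary cubic form with no fixed divisor takes infinitely many prime values on $\Z^2$. However, it takes only $O(X^{2/3})$ positive values up to $X$ there. We do not prove Theorem \ref{m2} for the irreducible forms that it excludes; the obstacle is explained in Remark \ref{obstacle}.

Finally, one expects both proportions in Theorem \ref{m1} to be $1/2$. Proving this would require control of the higher descents, which our method does not give.

\section{The descent by $3$-isogeny}\label{s2}

Fix $d$ and $e$. Let $S$ be a finite set of places containing $\infty$ and the primes dividing $6d$. Let $\Q_S$ be the maximal extension of $\Q$ unramified outside $S$, and put $G_S=\Gal(\Q_S/\Q)$. We write $G_v$ for a decomposition group at $v$ in $G_\Q$. The letters $p$ and $q$ denote primes outside $S$, dimensions are over $\F_3$, and cochains are continuous.

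Write $E_n=E_{d,n}$ and $E'_n=E_{-27d,n}$. We have the $3$-isogeny
$$\phi:E_n\to E_n',\qquad (x,y)\mapsto\left(\frac{x^3+4dn^2}{x^2},\ \frac{y(x^3-8dn^2)}{x^3}\right),$$
and its dual $\phi':E'_n\to E_n$. Replacing $d$ by $-27d$ interchanges the two curves. Hence every definition and statement below has a \emph{mirror image}, in which primed and unprimed objects are exchanged, and we use both.

Let $\kappa_n(\sigma)=\sigma(\sqrt[3]{n})/\sqrt[3]{n}\in\mu_3$ be the Kummer cocycle of the real cube root of $n$. For $\zeta\in\mu_3$, put $[\zeta](x,y)=(\zeta^2x,y)$. We identify $E_1(\ovl\Q)$ with $E_n(\ovl\Q)$ by $(x,y)\mapsto(n^{2/3}x,ny)$, and do the same for $E'_n$. These identifications commute with $\phi$. The Galois action on $E_n$ becomes $P\mapsto[\kappa_n(\sigma)]\sigma P$.

The kernels $M=E_n[\phi]$ and $M'=E'_n[\phi']$ are the groups of fixed points of $\mu_3$. So they are Galois modules independent of $n$, and the Weil pairing $M\times M'\to\mu_3$ is also independent of $n$. The Galois group acts on $M$ and $M'$ through the quadratic characters of $\Q(\sqrt d)$ and $\Q(\sqrt{-3d})$. In particular $M\not\simeq M'$. Put
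$$\tau=\dim M(\Q)+\dim M'(\Q).$$
Thus $\tau=1$ if $d$ or $-3d$ is a square, and $\tau=0$ otherwise.

For $\zeta\neq1$, the endomorphism $[\zeta]-1$ has kernel $M$ and square $-3[\zeta]$. Hence the rule
\begin{equation}\label{dot}
\zeta\cdot\phi(P)=[\zeta]P-P\qquad(P\in E_1[3])
\end{equation}
defines a non-zero equivariant pairing $\mu_3\times M'\to M$. Let $\partial_n$ be the coboundary operator for the Galois module $E_n[3]$. For a cochain $h$ with values in the group $E_1[3]$, and positive rationals $n$ and $u$, it follows from \eqref{dot} that
\begin{equation}\label{twist}
\partial_{nu}h=\partial_nh+\kappa_u\cup\phi(h).
\end{equation}

Let $\mc L_{n,v}\subset H^1(\Q_v,M)$ be the Kummer image of $E'_n(\Q_v)$, and let $\mc L'_{n,v}\subset H^1(\Q_v,M')$ be that of $E_n(\Q_v)$. These subspaces are orthogonal complements under local duality. At a prime $v\neq3$ of good reduction they are the unramified subspaces. They define the Selmer groups
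$$A_n=\Sel_\phi(E_n)\subset H^1(\Q,M),\qquad A'_n=\Sel_{\phi'}(E'_n)\subset H^1(\Q,M').$$
If $u$ is a cube in $\Q_v$, then $\kappa_u=\partial\zeta$ on $G_v$ for some $\zeta\in\mu_3$, and
\begin{equation}\label{localiso}
[\zeta]^{-1}:E_n\to E_{nu}\quad\text{is an isomorphism over }\Q_v .
\end{equation}
This map and its mirror image commute with $\phi$ and are the identity on $M$ and $M'$. So $\mc L_{n,v}$ and $\mc L'_{n,v}$ depend only on the class of $n$ in $\Q_v^\times/\Q_v^{\times3}$.

We now recall the Cassels--Tate pairing on $A'_n$. Let $x,y$ be cocycles whose classes lie in $A'_n$. Choose a cochain $\tilde x$ with values in $E_n[3]$ such that $\phi(\tilde x)=x$. Then $\partial_n\tilde x$ has values in $M$. Since $H^3(\Q,\mu_3)=0$, there is a $\mu_3$-valued $2$-cochain $\eta$ with $\partial\eta=\partial_n\tilde x\cup y$. For every $v$, choose a cocycle $\tilde x_v:G_v\to E_n[3]$ which lifts $x|_{G_v}$ and whose class comes from $E_n(\Q_v)$. Identifying $\frac13\Z/\Z$ with $\F_3$, set
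\begin{equation}\label{ct}
\langle x,y\rangle_n=\sum_v\inv_v\big((\tilde x-\tilde x_v)\cup y-\eta\big).
\end{equation}

\begin{prop}[Cassels, Tate]\label{cassels}
The value \eqref{ct} does not depend on the choices, including those of the groups $G_v$. It defines an alternating form on $A'_n$, whose radical $\rad A'_n$ is the image of $\phi:\Sel_3(E_n)\to A'_n$.
\end{prop}

For this see \cite{cassels,fisher}. The description by cochains is that of \cite[\S3]{ms}, which is applied to these curves in \cite{ks}. The mirror image is an alternating form on $A_n$.

\begin{lem}\label{corank}
The integer $\dim\rad A_n+\dim\rad A'_n-\tau-r_3(E_n)$ is non-negative and even.
\end{lem}

\begin{proof}
We omit the index $n$. Since $\phi'\phi=3$, we have
\begin{equation}\label{mw}
\dim E'(\Q)/\phi E(\Q)+\dim E(\Q)/\phi'E'(\Q)=\rank E(\Q)+\tau .
\end{equation}
Let $D$ and $D'$ be the maximal divisible subgroups of $\Sha(E)[3^\infty]$ and $\Sha(E')[3^\infty]$. The maps $\phi:D\to D'$ and $\phi':D'\to D$ are surjective. Hence
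$$\dim D[\phi]+\dim D'[\phi']=\corank D,\qquad D'[\phi']=\phi(D[3]).$$
By Proposition \ref{cassels}, $\rad A'$ contains the kernel $E(\Q)/\phi'E'(\Q)$ of $A'\to\Sha(E')$, and its image in $\Sha(E')$ is $\phi(\Sha(E)[3])$. Therefore
$$\dim\rad A'\geq\dim E(\Q)/\phi'E'(\Q)+\dim D'[\phi'].$$
Adding the mirror image and using \eqref{mw} proves the non-negativity.

For the parity, we use the standard exact sequence
$$0\to M(\Q)\to E(\Q)[3]\to M'(\Q)\to A\to\Sel_3(E)\to\rad A'\to0 .$$
It gives $\rank E(\Q)+\dim\Sha(E)[3]=\dim A+\dim\rad A'-\tau$. The left side is congruent to $r_3(E)$ modulo $2$, because $\Sha(E)[3^\infty]/D$ carries a non-degenerate alternating form \cite{cassels}. Finally, $\dim A\equiv\dim\rad A\bmod2$.
\end{proof}

From now on $n=p^e$. Let
$$T=\prod_{v\in S,\ v\neq\infty}\Z_v^\times/\Z_v^{\times3},$$
and let $t=t(p)$ be the image of $p$ in $T$. The local conditions at $v\in S$ depend only on $t$, so we may define
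$$B_t=\{x\in H^1(G_S,M): x|_{G_v}\in\mc L_{n,v}\text{ for all }v\in S\},\qquad b_t=\dim B_t.$$
The groups $B_t$ and $A_n$ are defined by the same local conditions away from $p$. Hence they have the common subspace
$$U_p=\ker\big(B_t\to H^1(\Q_p,M)\big)=\ker\big(A_n\to H^1(\Q_p,M)\big).$$
We also put
$$\e=\dim M(\Q_p)=\dim H^1_{\mathrm{ur}}(\Q_p,M),\qquad\lambda=\dim B_t/U_p,$$
so that $0\leq\lambda\leq\e\leq1$. The mirror images are $B'_t$, $b'_t$, $U'_p$, $\e'$ and $\lambda'$.

\begin{lem}\label{compare}
There is an integer $i\geq0$ such that
$$\dim A_n/U_p=\e'-\lambda'-i,\qquad\dim A'_n/U'_p=\e-\lambda-i.$$
If $d$ is a square, then $\e=1$ and $\lambda=0$.
\end{lem}

\begin{proof}
By Lemma \ref{atp}, $\mc L_{n,p}$ has dimension $\e'$ and meets $H^1_{\mathrm{ur}}(\Q_p,M)$ trivially. So local duality pairs it perfectly with $H^1_{\mathrm{ur}}(\Q_p,M')$. Let $x\in A_n$ and $y\in B'_t$. The local invariants of $x\cup y$ vanish away from $p$, and hence also at $p$. Thus $A_n/U_p\subset\mc L_{n,p}$ is orthogonal to $B'_t/U'_p\subset H^1_{\mathrm{ur}}(\Q_p,M')$. This gives $\dim A_n/U_p\leq\e'-\lambda'$, which defines $i$.

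The Greenberg--Wiles formula \cite[(8.7.9)]{nsw}, applied to $A_n$ and to $B_t$, gives
$$\dim A_n-\dim A'_n=b_t-b'_t+\e'-\e .$$
As $\dim U_p=b_t-\lambda$ and $\dim U'_p=b'_t-\lambda'$, the second equality follows.

If $d$ is a square, then $M\subset E_n(\Q)$. By the mirror image of Lemma \ref{atp}, a generator of $M$ gives a class in $A'_n$ which is ramified at $p$. So $1\leq\dim A'_n/U'_p\leq\e-\lambda$.
\end{proof}

Call $p$ \emph{generic} if the Cassels--Tate forms, restricted to $U_p$ and to $U'_p$, both have radical of dimension at most $1$. For an integer $m$, let $\ovl m\in\{0,1\}$ be its residue modulo $2$. Define
\begin{equation}\label{k}
k(p)=\ovl{b_t-\lambda}+\ovl{b'_t-\lambda'}+(\e-\lambda)+(\e'-\lambda')-\tau .
\end{equation}

\begin{prop}\label{criterion}
If $p$ is generic and $k(p)\in\{0,1\}$, then $r_3(E_{p^e})=k(p)$.
\end{prop}

\begin{proof}
Let $V$ be a space with an alternating form, and let $U$ be a subspace. Since $U\cap\rad V\subset\rad U$, the integer $\dim\rad U+\dim V/U-\dim\rad V$ is non-negative. It is also even. Apply this to $U_p\subset A_n$ and to $U'_p\subset A'_n$. For generic $p$, the first two terms of \eqref{k} are $\dim\rad U_p$ and $\dim\rad U'_p$. Lemmas \ref{corank} and \ref{compare} now show that $k(p)-r_3(E_n)$ is non-negative and even.
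\end{proof}

\section{The variation of the Cassels--Tate pairing}\label{s3}

Put $L=\Q(\sqrt d,\sqrt{-3})$. Let $F$ be the maximal abelian extension of $L$ of exponent $3$ inside $\Q_S$, and let $\tilde F$ be the maximal such extension of $F$. Both are finite Galois extensions of $\Q$. Write $H=\Gal(\Q_S/F)$. Every $1$-cocycle of $G_S$ with values in $M$, $M'$ or $\F_3$ vanishes on $H$, and so factors through $\Gal(F/\Q)$.

By class field theory, $T$ is the maximal abelian quotient of $G_S$ of exponent $3$, and $t(p)$ is the image of a Frobenius element $g$ at $p$. A cocycle $x$ of $G_S$ with values in $M$ has trivial class at $p$ if and only if $x(g)\in(g-1)M$. Consequently $t$, $\e$, $\e'$, $U_p$, $U'_p$, $\lambda$, $\lambda'$ and $k(p)$ depend only on the image of $g$ in $\Gal(F/\Q)$.

\begin{lem}\label{indep}
Let $N_1,\dots,N_s$ be pairwise non-isomorphic $\Gal(L/\Q)$-modules of order $3$. Then evaluation of cocycles gives a surjection
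$$\Gal(F/L)\to\prod_j\Hom\big(H^1(G_S,N_j),N_j\big).$$
\end{lem}

\begin{proof}
Choose a generator of each $N_j$. As $[L:\Q]$ is prime to $3$, restriction embeds the groups $H^1(G_S,N_j)$ into distinct $\Gal(L/\Q)$-eigenspaces of $\Hom(\Gal(F/L),\F_3)$. So their direct sum embeds, and the lemma is the dual statement.
\end{proof}

Composing \eqref{dot} with the Weil pairing gives a map $\mu_3\times M'\times M'\to\mu_3$. It has the form $(\zeta,m_1,m_2)\mapsto\zeta^{\psi(m_1,m_2)}$, where $\psi:M'\times M'\to\F_3$ is a non-zero Galois invariant bilinear form. The form $\psi$ is symmetric because $\dim M'=1$. Cup products of two $M'$-valued cochains will be taken with respect to $\psi$.

\begin{lem}\label{gamma}
Let $x,y$ be cocycles of $G_S$ whose classes lie in $B'_t$. Then there is a cochain $\gamma:G_S\to\F_3$ with $\partial\gamma=x\cup y$. Any such cochain has the following properties.
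\begin{enumerate}
\item $\gamma(gz)=\gamma(g)+\gamma(z)$ for $g\in G_S$ and $z\in H$.
\item For $g,h\in\Gal(\Q_S/L)$, the commutator $z=(hg)^{-1}gh$ lies in $H$, and
$$\gamma(z)=\psi(x(h),y(g))-\psi(x(g),y(h)).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\in S$. By local duality, $H^2(\Q_v,\F_3)=0$ unless $v\equiv1\bmod3$. In that case $\dim\mc L'_{n,v}\leq1$ by Lemma \ref{atv}. The cup product on $H^1(\Q_v,M')$ is alternating, since $\psi$ is symmetric. So the class of $x\cup y$ is trivial at every $v\in S$.

By Poitou--Tate duality \cite[(8.6.7)]{nsw}, the kernel of $H^2(G_S,\F_3)\to\prod_{v\in S}H^2(\Q_v,\F_3)$ is dual to the group of $S$-units of $\Q$, modulo cubes, which are cubes at every $v\in S$. This group is trivial, as one sees by taking valuations. Hence $\gamma$ exists.

The equation $\partial\gamma=x\cup y$ reads
$$\gamma(gh)=\gamma(g)+\gamma(h)-\psi(x(g),gy(h)).$$
Since $y$ vanishes on $H$, we obtain (1). In (2), $z$ lies in $H$ because $F/L$ is abelian. Then (1) gives $\gamma(z)=\gamma(gh)-\gamma(hg)$, and the formula follows.
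\end{proof}

\begin{prop}\label{variation}
Let $p\neq q$ be primes having Frobenius elements $g$ and $gz$ in $G_S$, where $z\in H$. Let $x,y$ be cocycles of $G_S$ with classes in $U'_p=U'_q$, and let $\gamma$ be as in Lemma \ref{gamma}. Then
$$\langle x,y\rangle_{q^e}-\langle x,y\rangle_{p^e}=\pm e\,\gamma(z),$$
where the sign depends only on the normalisation of the local invariants.
\end{prop}

\begin{proof}
Put $n=p^e$ and $u=(q/p)^e$. Choose $G_p$ and $G_q$ so that their Frobenius elements map to $g$ and $gz$. Choose $\tilde x$ and $\eta$ as in \eqref{ct} for $E_n$. By \eqref{twist},
$$\partial_{nu}\tilde x\cup y=\partial\eta+\kappa_u\cup x\cup y=\partial(\eta-\kappa_u\cup\gamma).$$
So for $E_{nu}$ we may use the same $\tilde x$, together with $\eta-\kappa_u\cup\gamma$. Let $\tilde x_v$ and $\tilde x_v^*$ denote the local lifts for $E_n$ and $E_{nu}$. Then
$$\langle x,y\rangle_{nu}-\langle x,y\rangle_n=\sum_v\inv_v(c_v),\qquad c_v=(\tilde x_v-\tilde x^*_v)\cup y+\kappa_u\cup\gamma .$$
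We consider three kinds of places.

Suppose first that $v\in S$. Since $t(p)=t(q)$, the number $u$ is a cube in $\Q_v$, so $\kappa_u=\partial\zeta$ on $G_v$. By \eqref{localiso} and \eqref{dot}, we may take $\tilde x_v^*=[\zeta]^{-1}\tilde x_v=\tilde x_v-\zeta\cup x$. Then
$$c_v=\zeta\cup\partial\gamma+\partial\zeta\cup\gamma=\partial(\zeta\cup\gamma),$$
and $\inv_v(c_v)=0$.

Next suppose that $v\notin S\cup\{p,q\}$. Both curves have good reduction at $v$, so all the cochains in $c_v$ factor through the unramified quotient $\hat\Z$ of $G_v$. Since $H^2(\hat\Z,\mu_3)=0$, again $\inv_v(c_v)=0$.

Finally let $v\in\{p,q\}$. Choose $m\in M'$ with $x(g)=(g-1)m$. Then also $x(gz)=(gz-1)m$, so $x=\partial m$ on both $G_p$ and $G_q$. Choose $P\in E_1[3]$ with $\phi(P)=m$. We may take the coboundaries $\tilde x_v=\partial_nP$ and $\tilde x^*_v=\partial_{nu}P$. By \eqref{twist},
$$c_v=\kappa_u\cup(\gamma-m\cup y).$$
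On $G_v$, the cochain $\chi=\gamma-m\cup y$ is an unramified homomorphism to $\F_3$. By local class field theory, $\inv_v(c_v)=\pm\ord_v(u)\chi(\mathrm{Frob}_v)$, with a sign independent of $v$. As $y(gz)=y(g)$, the places $p$ and $q$ together contribute $\pm e(\gamma(gz)-\gamma(g))=\pm e\gamma(z)$.
\end{proof}

Write $\Alt(U)$ for the space of alternating forms on $U$. For $\sigma\in\Gal(F/\Q)$, let $\mc P_\sigma$ be the set of primes outside $S$ which have $\sigma$ as a Frobenius element.

\begin{thm}\label{equi}
Fix $\sigma\in\Gal(F/\Q)$, and let $U$ and $U'$ be the common values of $U_p$ and $U'_p$ for $p\in\mc P_\sigma$. As $p$ runs over $\mc P_\sigma$, the pair of Cassels--Tate forms on $U$ and $U'$ is equidistributed in $\Alt(U)\times\Alt(U')$ with respect to natural density.
\end{thm}

\begin{proof}
Denote the pair of forms by $\omega(p)$. Choose cocycles $x_i$ representing a basis of $U'$. For $i<j$, let $\gamma_{ij}$ be a cochain attached to $(x_i,x_j)$ by Lemma \ref{gamma}. To $z\in H$ attach the alternating form on $U'$ with entries $\pm e\gamma_{ij}(z)$, the sign being that of Proposition \ref{variation}. Do the same for $U$. By Lemma \ref{gamma}(1), we obtain a homomorphism
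$$\rho:H\to\Alt(U)\times\Alt(U'),$$
which factors through $\Gal(\tilde F/F)$.

We claim that $\rho$ is surjective. Fix $i<j$, and apply Lemma \ref{indep} to $M$ and $M'$. It gives $g\in\Gal(\Q_S/L)$ at which $x_i$ is non-zero and all the other basis cocycles of $U$ and $U'$ vanish. Let $h$ be a similar element for $x_j$. By Lemma \ref{gamma}(2), the image of $(hg)^{-1}gh$ has trivial component in $\Alt(U)$, and its component in $\Alt(U')$ is non-zero exactly in the positions $(i,j)$ and $(j,i)$. These elements and their mirror images span the target, which proves the claim.

Fix $p_0\in\mc P_\sigma$ and a Frobenius element $g_0\in\Gal(\tilde F/\Q)$ of $p_0$ above $\sigma$. Let $X=g_0\Gal(\tilde F/F)$. If $p\neq p_0$ has a Frobenius element $g_0z\in X$, then Proposition \ref{variation} and its mirror image give
$$\omega(p)=\omega(p_0)+\rho(z).$$
So $\omega(p)$ is a function of the Frobenius class of $p$ in $\Gal(\tilde F/\Q)$, and this function takes each value equally often on $X$. A conjugacy class $C$ which meets $X$ has size $|C\cap X|$ times the size of the class of $\sigma$. The theorem now follows from the Chebotarev density theorem.
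\end{proof}

\begin{cor}\label{generic}
The generic primes have relative density at least $\beta^2$ in $\mc P_\sigma$. The density is at least $\frac32\beta^2$ if $\dim U$ or $\dim U'$ is odd.
\end{cor}

\begin{proof}
The proportion of alternating forms on $\F_3^{m}$ whose radical has dimension at most $1$ is $\prod_{j=0}^{s-1}(1-3^{-2j-1})\geq\beta$ if $m=2s$. It is $\prod_{j=1}^{s}(1-3^{-2j-1})\geq\frac32\beta$ if $m=2s+1$.
\end{proof}

\section{The twists of corank zero and one}\label{s4}

It remains to find how often $k(p)$ is $0$ or $1$. Since $r_3$ is an isogeny invariant, we may assume that $d$ is a square when $\tau=1$. In that case $M\simeq\F_3$ and $M'\simeq\mu_3$.

By the Chebotarev density theorem, we may compute with a uniformly random $\sigma\in\Gal(F/\Q)$. If $\e=0$, then $U_p=B_t$. If $\e=1$, then $U_p$ is the kernel of the linear map
$$\ell_\sigma:B_t\to M,\qquad x\mapsto x(\sigma).$$
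Its mirror image $\ell'_\sigma$ is defined when $\e'=1$.

\begin{lem}\label{prob}
Every value of $t\in T$ has the same probability. Conditionally on $t$, the following hold.
\begin{enumerate}
\item If $\tau=0$, then $(\e,\e')$ is uniform in $\{0,1\}^2$. Given $(\e,\e')$, those of $\ell_\sigma$ and $\ell'_\sigma$ which are defined are uniform and independent.
\item If $d$ is a square, then $\e=1$, $\lambda=0$ and $\e'$ is uniform in $\{0,1\}$. Given $\e'=1$, the map $\ell'_\sigma$ is uniform.
\end{enumerate}
\end{lem}

\begin{proof}
The images of $\sigma$ in the $3$-group $T$ and in the $2$-group $\Gal(L/\Q)$ are uniform and independent, and the second determines $(\e,\e')$. The field $L$ is biquadratic in case (1) and quadratic in case (2). With $\sigma|_L$ fixed, $\sigma$ is uniform in a coset of $\Gal(F/L)$. Note that $T=\Hom(H^1(G_S,\F_3),\F_3)$. Now apply Lemma \ref{indep} to $\F_3,M,M'$ in case (1), and to $\F_3,M'$ in case (2). The equality $\lambda=0$ is part of Lemma \ref{compare}.
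\end{proof}

When $d$ is a square, we cannot use $\lambda$ to change the parity of $\dim U_p$. We vary $t$ instead.

\begin{lem}\label{diag}
If $d$ is a square, then $B_t=0$ for some $t\in T$.
\end{lem}

\begin{proof}
Fix a generator $P$ of $M$. Identify $M$ with $\F_3$ by means of $P$, and $\mu_3$ with $M'$ by $\zeta\mapsto\zeta\cdot P$. Let $\theta_n\in A'_n$ be the Kummer class of $P\in E_n(\Q)$. The mirror image of \eqref{twist} gives $\theta_n=\theta_1+\kappa_n$.

Let $v_1,\dots,v_s$ be the primes in $S$ which are not congruent to $2$ modulo $3$. For each $j$, let $\chi_j$ be a cubic character ramified only at $v_j$. These form a basis of $H^1(G_S,\F_3)$. Put $n=p^e$ and $t=t(p)$, and define
$$R_{ij}=\inv_{v_i}(\chi_j\cup\theta_1),\qquad z_i=\inv_{v_i}(\chi_i\cup\kappa_n).$$
The number $n$ is a unit at $v_i$, so $\inv_{v_i}(\chi_j\cup\kappa_n)=0$ for $j\neq i$. An element $\sum a_j\chi_j$ of $B_t$ is orthogonal to $\theta_n$ at every $v_i$. Hence $(a_j)$ lies in the kernel of the matrix
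$$(R_{ij})+\mathrm{diag}(z_1,\dots,z_s).$$
The $R_{ij}$ do not depend on $t$. Since $\chi_i$ is ramified at $v_i$, the map $t\mapsto(z_i)$ is a bijection $T\to\F_3^s$. The $i$th leading principal minor of our matrix is an affine function of $z_i$, whose slope is the previous minor. So we can choose $z_1,\dots,z_s$ in turn to make all these minors non-zero. For the resulting $t$ we have $B_t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{m1}]
Fix $t$. Each row of the table below gives a condition on $\sigma$ and the value of $k$ which it forces by \eqref{k}. Recall that $\lambda=1$ implies $\e=1$, and that $\lambda'=1$ implies $\e'=1$. When $\tau=0$, the parities $(0,1)$ are the mirror image of $(1,0)$ and are omitted.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{cclcl}
\tau&(\ovl{b_t},\ovl{b'_t})&\text{condition}&k&\text{weight}\\
\hline
0&(0,0)&\e+\e'=1&1&\frac12\\
0&(1,0)&\e=\e'=0&1&\frac14\cdot\frac32\\
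0&(1,0)&\lambda=\e'=1&1&\frac14\cdot\frac23\\
0&(1,1)&\e+\e'=\lambda+\lambda'=1&1&\frac12\cdot\frac23\cdot\frac32\\
1&(0,0)&\e'=1&1&\frac12\\
1&(0,1)\text{ or }(1,0)&\e'=0&1&\frac12\cdot\frac32\\
1&(1,1)&\lambda'=1&1&\frac12\cdot\frac23\cdot\frac32\\
\hline
0&(0,0)&\e=\e'=0&0&\frac14\\
0&(1,0)&\lambda=1,\ \e'=0&0&\frac14\cdot\frac23\\
0&(1,1)&\lambda=\lambda'=1&0&\frac14\cdot\frac23\cdot\frac23\\
1&(0,0)&\e'=0&0&\frac12\\
1&(0,1)&\lambda'=1&0&\frac12\cdot\frac23\\
\hline
\end{array}
$$
The first factor of each weight is the probability of the required values of $(\e,\e')$, by Lemma \ref{prob}. Each factor $\frac23$ is a lower bound for the probability that $\ell_\sigma$ or $\ell'_\sigma$ is non-zero on a space of odd dimension. A factor $\frac32$ appears only where $\dim U_p$ or $\dim U'_p$ is necessarily odd. By Corollary \ref{generic}, the generic primes satisfying the condition of a row have density at least $\beta^2$ times its weight, relative to the primes with $t(p)=t$. By Proposition \ref{criterion}, they have $r_3(E_{p^e})=k$.

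For every $t$, the weights with $k=1$ add up to at least $\frac12$. Here the second and third rows describe disjoint events, of total weight $\frac{13}{24}$. This proves (1).

If $\tau=0$, then every $t$ has a row with $k=0$ and weight at least $\frac19$. If $\tau=1$, then the class $t$ of Lemma \ref{diag} has $b_t=0$, so one of the last two rows applies to it. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cubes}]
Conjecture \ref{conj} follows from Theorems \ref{m1} and \ref{converse}. Now take $d=-432N^2$ and $p\nmid6N$. The cube-free part of $|N|p^e$ exceeds $2$, so it is classical that the curve $x^3+y^3=Np^ez^3$ has no rational torsion point other than $(1:-1:0)$. Hence $Np^e$ is a sum of two rational cubes if and only if $E_{d,p^e}(\Q)$ has positive rank. The rank is $0$ when $r_3(E_{d,p^e})=0$. By Theorem \ref{converse}, it is $1$ when $r_3(E_{d,p^e})=1$.
\end{proof}

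\section{The primes represented by a binary cubic form}\label{s5}

Theorem \ref{equi} allows us to prescribe the radical of the pairing, and not only its dimension. We use this to force a given torsor to have a rational point, following a strategy of Swinnerton-Dyer \cite{sd}; compare also \cite{morgan}.

Let $f$ be a binary cubic form of discriminant $\Delta\neq0$, and take $d=16\Delta$ and $e=1$. The plane cubic
$$C_n:f(x,y)=nz^3$$
has Jacobian $E_n$ (see, for example, \cite{bes}). The three points of $C_n$ with $z=0$ are the fixed points of $\mu_3$ acting on $z$, so they form a torsor under $M$. Its class $c\in H^1(\Q,M)$ maps to the class of $C_n$ in $H^1(\Q,E_n)$. The torsor is the set of roots of $f$, with $M$ acting by cyclic permutations. So $c$ is independent of $n$ up to sign, and $c=0$ if and only if $f$ is reducible. We enlarge $S$ so that $c\in H^1(G_S,M)$.

\begin{proof}[Proof of Theorem \ref{m2}]
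Clearly (2) implies (1). Suppose that $f$ is primitive. Then it has at most three zeros in $\mathbb P^1(\F_v)$, so it takes a unit value on $\Z_v^2$ unless $v=2$ and there are three simple zeros. In that case $f$ has a root over $\Q_2$. The smooth curve $C_1$ then has a $\Q_2$-point, and hence one with $z\neq0$. So (1) holds for primitive $f$.

It remains to show that (1) implies (2). If $f$ is reducible, then $C_p\simeq E_p$. By Corollary \ref{cubes}, this curve has infinitely many rational points for a positive proportion of the primes $p$, and at most three of them have $z=0$.

Assume now that $f$ is irreducible. Then $c\neq0$, and $\tau=0$ by hypothesis. By (1), we can choose $t\in T$ such that $C_p(\Q_v)\neq\emptyset$ for all $v\in S$ whenever $t(p)=t$. This means that $c\in B_t$. By Lemma \ref{prob}(1), there is a $\sigma\in\Gal(F/\Q)$ with this value of $t$ such that:
\begin{itemize}
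\item if $b_t$ is odd, then $\e=0$;
\item if $b_t$ is even, so that $b_t\geq2$, then $\e=1$, $\ell_\sigma\neq0$ and $\ell_\sigma(c)=0$;
\item if $b'_t$ is even, then $\e'=0$;
\item if $b'_t$ is odd, then $\e'=1$ and $\ell'_\sigma\neq0$.
\end{itemize}
Let $p\in\mc P_\sigma$. We have $\lambda=\e$ and $\lambda'=\e'$, so Lemma \ref{compare} gives $A_p=U_p$ and $A'_p=U'_p$. The first space has odd dimension and contains $c$, and the second has even dimension. By Theorem \ref{equi}, a positive proportion of the primes in $\mc P_\sigma$ satisfy
$$\rad A_p=\F_3\,c,\qquad\rad A'_p=0.$$
For these primes $r_3(E_p)=1$ by Lemma \ref{corank}, and so $\rank E_p(\Q)=1$ by Theorem \ref{converse}. The two quotients in \eqref{mw} lie in $\rad A_p$ and $\rad A'_p$, and their dimensions add up to $1$. Hence $c$ comes from $E'_p(\Q)$, and its image in $H^1(\Q,E_p)$ is trivial. Thus $C_p$ has a rational point. It has $z\neq0$ because $f$ is irreducible.
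\end{proof}

\begin{remark}\label{obstacle}
Suppose that $f$ is irreducible and $\tau=1$. Then one of $\lambda$ and $\lambda'$ is always $0$, by Lemma \ref{compare}. Local solubility also restricts $t$, so Lemma \ref{diag} is not available. We are therefore unable in general to arrange the parities used above.
\end{remark}

\appendix

\section{Local computations}

We keep the notation of Section \ref{s2}. For a prime $v\neq3$, the group of $\Q_v$-points of an elliptic curve has a pro-$v$ subgroup of finite index. It is therefore the product of its finite $3$-primary torsion subgroup and a uniquely $3$-divisible group. Only the first factor contributes to the kernel and cokernel of a $3$-isogeny.

\begin{lem}\label{atp}
Let $p\notin S$ and $n=p^e$. The Kummer map restricts to an isomorphism $M'(\Q_p)\to\mc L_{n,p}$, and every non-zero class in $\mc L_{n,p}$ is ramified.
\end{lem}

\begin{proof}
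The curve $E'_1$ has good reduction at $p$, and $\kappa_n$ maps the inertia group onto $\mu_3$. So the inertia invariants of $E'_n[3^\infty]$ are the fixed points of $\mu_3$, namely $M'$. Thus $E'_n(\Q_p)[3^\infty]=M'(\Q_p)$, and this group maps onto $\mc L_{n,p}$.

Let $m=\phi(P)$ be a non-zero element of $M'(\Q_p)$. By \eqref{twist}, its Kummer class is represented by $\partial_nP=\partial_1P+\kappa_n\cup m$. On the inertia group, the first term vanishes and the second is a non-zero homomorphism. So the class is ramified.
\end{proof}

\begin{lem}\label{atv}
If $v\equiv1\bmod3$, then $\mc L_{n,v}$ and $\mc L'_{n,v}$ have dimension at most $1$ for every $n$.
\end{lem}

\begin{proof}
The number $-27=(\sqrt{-3})^6$ is a sixth power in $\Q_v$, so $E_n$ and $E'_n$ are isomorphic over $\Q_v$. Hence $E_n(\Q_v)[3^\infty]$ and $E'_n(\Q_v)[3^\infty]$ have the same order. The cokernels of $\phi$ and $\phi'$ on these groups then have the same orders as their kernels, which are at most $3$.
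\end{proof}

\end{document}
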